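# A short proof of regularity for H-systems and for n-harmonic maps with n/2 derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miśkiewicz, Petraszczuk and Strzelecki proved that, in even dimension $n$, weak solutions of $H$-systems and weakly $n$-harmonic maps are Hölder continuous if they belong to $W^{n/2,2}$. We give a short proof of both statements. It uses no Hardy spaces, singular integrals, commutator estimates, Hodge decomposition or Coulomb gauge. For $H$-systems it needs only $u\in W^{1,n}$ and $H$ bounded, in any dimension $n\ge2$.

## 1. Introduction

Let $\mathbb B$ be the unit ball of $\mathbb R^n$, $n\ge2$. Write $\Delta_nu=\operatorname{div}(|\nabla u|^{n-2}\nabla u)$ and, for maps into $\mathbb R^{n+1}$, $Ju=\partial_1u\times\dots\times\partial_nu$.

**Theorem A.** *Let $u\in W^{1,n}(\mathbb B,\mathbb R^{n+1})$ be a weak solution of $-\Delta_nu=g$, where $|g|\le\Lambda|Ju|$ a.e. for some constant $\Lambda$. Then $u$ is locally Hölder continuous. In particular, this holds for the $H$-system $-\Delta_nu=H(u)Ju$ with any bounded Borel function $H$.*

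**Theorem B.** *Let $n$ be even, and let $N\subset\mathbb R^d$ be a smooth compact submanifold without boundary, with second fundamental form $A$. Every weak solution $u\in W^{n/2,2}(\mathbb B,N)$ of*
$$-\Delta_nu=|\nabla u|^{n-2}A_u(\nabla u,\nabla u)$$
*is locally Hölder continuous.*

### Previous results

For $n=2$, Theorem B is due to Hélein [9]. The planar $H$-system was treated by Bethuel [1] for bounded Lipschitz $H$, and by Rivière [14] for bounded $H$.

Miśkiewicz, Petraszczuk and Strzelecki proved Theorem B [13, Theorem 1.2]. They also proved regularity for the $H$-system when $n$ is even, $H$ is bounded and Lipschitz, and $u\in W^{n/2,2}$ [13, Theorem 1.1].

Martino and Schikorra [11] weakened the hypothesis of Theorem B to the Lorentz condition $\nabla u\in L^{n,2}$. They also treated bounded Lipschitz $H$ when $\nabla u\in L^{n,n/(n-1)}$. Their proof uses the Coulomb gauge, commutators, Hodge decomposition and Iwaniec's stability theorem, together with ideas from nonlinear potential theory.

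Recently Kolasiński [10] treated bounded continuous $H$ when $|\nabla u|^n/|Ju|$ is bounded where $|u|$ is large. He records that continuity of general $W^{1,n}$ solutions for $n\ge3$ is open even for bounded Lipschitz $H$; see [15, Problem 2.4].

### What is new

Since $W^{n/2,2}\subset W^{1,n}$, Theorems A and B contain both main theorems of [13]. Theorem A also solves the open problem just mentioned. In Theorem B only the proof is new: we claim nothing about $n$-harmonic maps that are merely in $W^{1,n}$, $n\ge3$. The proofs compare as follows.

| Step | In [13] | Here |
|---|---|---|
| Test map for the decay estimate | $L^p$ Hodge decomposition; stability theorems of Iwaniec and Iwaniec–Sbordone | an explicit truncation |
| Jacobian term | Hardy space bound for Jacobians; $\mathcal H^1$–BMO duality; commutator theorem | testing with the gradient of a convex function |
| Curvature of $N$ | Uhlenbeck–Rivière gauge with Morrey estimates; commutator theorem | a linear ODE |
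| Use of $W^{n/2,2}$ | quoted Gagliardo–Nirenberg inequality with a BMO factor | a finite difference, for Theorem B only |

We use basic real analysis: the Sobolev–Poincaré inequality, Rellich's theorem, the maximal theorem, Morrey's Dirichlet growth theorem, the area formula, and Lusin approximation of Sobolev maps by $C^1$ maps. The only other input, needed for Theorem A alone, is the textbook existence theorem for Brenier's map, stated in Section 3.

**Sources of the ideas.** Working with an exponent slightly below $n$ and using Widman's hole filling follows [13]. Bounded truncations are the classical test maps for $L^1$ data [2, 5]. Testing a positive tensor with Brenier's map is Serre's argument [17], which descends from Gromov's proof of the isoperimetric inequality. The tensor implicit in Section 3 is the one studied in [10], and projections onto planes are used for Michael–Simon inequalities in [4, 7]. Section 4 combines the projected averages of Schoen and Uhlenbeck [16], an elementary analogue of Tao's caloric gauge [18], Cartan's development of curves, and Hedberg's pointwise method [8].

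## 2. A decay lemma

A *test map* is a compactly supported map in $W^{1,n}\cap L^\infty$. Both systems have integrable right-hand sides, so all test maps are admissible, by mollification and dominated convergence. We write $\tau B$ for the concentric dilate of a ball $B$, and $B_s=B(0,s)$. Constants $C$ depend only on the dimensions, $\Lambda$ and $N$.

Lemma 1 will fix an exponent $p\in(n-1,n)$. For a ball $B$ of radius $r$, put
$$a(v,B)=r^{1-n/p}\|\nabla v\|_{L^p(B)},\qquad \varepsilon(B)=\sup_{B'\subset B}a(u,B'),$$
where the supremum is over balls. These quantities, both systems, and the integrals $\int|\nabla u|^n$ and $\int|\nabla^{n/2}u|^2$ are invariant under rescaling of the domain. By Hölder's inequality,
$$\varepsilon(B)\le C\|\nabla u\|_{L^n(B)}.\tag{1}$$
Thus $\varepsilon(B)\to0$ uniformly as the radius tends to zero.

For both theorems it suffices to find $\tau,\lambda\in(0,1)$ such that
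$$a(u,\tau B)\le\lambda\,\varepsilon(B)\quad\text{for all balls $B\subset\mathbb B$ of sufficiently small radius.}\tag{2}$$
Indeed, $B'\subset\tau B$ implies $\tau^{-1}B'\subset B$, so (2) gives $\varepsilon(\tau B)\le\lambda\varepsilon(B)$. Iteration gives $a(u,B(x,r))=O(r^\alpha)$ for some $\alpha\in(0,1)$, locally uniformly in $x$. Morrey's Dirichlet growth theorem then gives $u\in C^{0,\alpha}_{\rm loc}$.

**Lemma 1.** *There are $p\in(n-1,n)$, $\theta\in(0,1)$ and $C$, depending only on $n$ and $m$, with the following property. Suppose that $v\in W^{1,n}(B,\mathbb R^m)$, $\delta\ge0$, and*
$$\Big|\int_B|\nabla v|^{n-2}\nabla v\cdot\nabla\varphi\Big|\le\delta^{n-1}\big(\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^n}\big)\tag{3}$$
*for all test maps $\varphi$ on $B$. Then $a(v,\tfrac12B)\le\theta\,a(v,B)+C\delta$.*

*Proof.* We may assume that $B=B_1$ and that $v$ has mean zero on $D=B_1\setminus B_{1/2}$. Let $q=n^2/(n+1)$. Then $q>n-1$, its Sobolev conjugate is $n^2$, and $(n-1)/q+1/n^2=1$.

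Let $p\in[q,n)$ and $p^*=np/(n-p)$. Until $p$ is fixed, all constants except $C_p$ are independent of $p$. Put
$$X=\|\nabla v\|_{L^p(D)},\quad Y=\|\nabla v\|_{L^p(B_{1/2})},\quad Z=\|\nabla v\|_{L^p(B_1)},\quad k=\|v\|_{L^{p^*}(B_1)}.$$
We may assume $k>0$. The Sobolev–Poincaré inequality gives
$$\|v\|_{L^{n^2}(D)}\le C\|\nabla v\|_{L^q(D)}\le CX,\qquad k\le C_pZ.\tag{4}$$

Fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. Set
$$w=\frac1{1+|v|/k},\qquad \varphi=\eta wv,\qquad I=\Big(\int\eta w^2|\nabla v|^n\Big)^{1/n}.$$
The derivative of $y\mapsto y/(1+|y|/k)$ at $y=v$ is symmetric. Its eigenvalue is $w^2$ in the radial direction and $w$ in the others. Therefore
$$\nabla v\cdot\nabla(wv)\ge w^2|\nabla v|^2,\qquad|\nabla(wv)|\le w|\nabla v|,\qquad|wv|\le\min(k,|v|).$$
Since $\eta^nw^n\le\eta w^2$, these bounds and (4) give $\|\nabla\varphi\|_{L^n}\le I+CX$. Inserting $\varphi$ in (3), we get
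$$I^n\le C\int_D|\nabla v|^{n-1}|v|+\delta^{n-1}(k+I+CX).$$
The integral is at most $CX^n$, by Hölder's inequality and (4). Young's inequality now gives
$$I\le C(X+R),\qquad R:=\delta+\delta^{1-1/n}k^{1/n}.$$
By the choice of $k$, we have $\|1/w\|_{L^{p^*}(B_1)}\le|B_1|^{1/p^*}+1\le C$. Hence
$$Y\le\|w\nabla v\|_{L^n(B_{1/2})}\,\|1/w\|_{L^{p^*}(B_1)}\le CI.$$

We have shown that $Y^p\le C_0(X^p+R^p)$, with $C_0$ independent of $p$. Add $C_0Y^p$ to both sides and use $X^p+Y^p=Z^p$. This gives
$$a(v,B_{1/2})^p=2^{n-p}Y^p\le\theta_0^p\,(Z^p+R^p),\qquad\theta_0^p:=\frac{2^{n-p}C_0}{1+C_0}.$$
Fix $p$ so close to $n$ that $\theta_0<1$. By (4) and Young's inequality, $R\le\frac12(1-\theta_0)Z+C\delta$. The lemma follows with $\theta=\frac12(1+\theta_0)$. ∎

From now on $p$ and $\theta$ are fixed, with $m=n+1$ in Section 3 and $m=\dim N$ in Section 4.

## 3. H-systems

We show that $u$ satisfies an isoperimetric inequality. It bounds $\int|Ju|$, and hence $\int|g|$, by $C\varepsilon^n$. This is one power of $\varepsilon$ better than the size $\varepsilon^{n-1}$ that is critical in Lemma 1.

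We use the following theorem of Brenier [3] and McCann [12]; see [19, Theorems 2.12 and 4.8].

> If $O\subset\mathbb R^n$ is bounded and open and $|O|=|B_\rho|>0$, there is a convex function $\Phi_0:\mathbb R^n\to\mathbb R\cup\{+\infty\}$, finite on $O$, such that $|\nabla\Phi_0|\le\rho$ and $\det D^2_{\rm ac}\Phi_0=1$ a.e. in $O$.

Here $\nabla\Phi_0$ is the optimal transport map from $O$ to $B_\rho$, and $D^2_{\rm ac}\Phi_0$ is the density of the absolutely continuous part of the Hessian. No regularity theory for this map is needed.

**Lemma 2.** *If $K\subset\mathbb R^n$ is compact and $|K|<|B_\rho|$, there is a smooth convex function $\Phi$ on $\mathbb R^n$, with bounded Hessian, such that $|\nabla\Phi|\le\rho$ everywhere and $\det D^2\Phi\ge1$ on $K$.*

*Proof.* Choose a bounded open set $O\supset K$ with $|O|=|B_\rho|$, and take $\Phi_0$ as above. Replace $\Phi_0$ by the supremum of its tangent planes at those points of $O$ where $|\nabla\Phi_0|\le\rho$. This leaves it unchanged on $O$ and makes it $\rho$-Lipschitz on $\mathbb R^n$.

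Let $\Phi=\zeta*\Phi_0$, where $\zeta\ge0$ is a mollifier of radius less than $\operatorname{dist}(K,\partial O)$. The Hessian of a convex function is a nonnegative matrix-valued measure, so $D^2\Phi\ge\zeta*D^2_{\rm ac}\Phi_0$. The function $\det^{1/n}$ is monotone and concave on nonnegative symmetric matrices. Jensen's inequality therefore gives $\det D^2\Phi\ge1$ on $K$. The other properties hold because $\Phi_0$ is convex and $\rho$-Lipschitz. ∎

**Lemma 3.** *If $u\in W^{1,n}(B_1,\mathbb R^{n+1})$ and $-\Delta_nu=g\in L^1(B_1)$, then for a.e. $s\in(0,1)$,*
$$\Big(\int_{B_s}|Ju|\Big)^{1-1/n}\le C\int_{B_s}|g|+C\int_{\partial B_s}|\nabla u|^{n-1}.\tag{5}$$

*Proof.* Each component of $Ju$ is $\pm\det\nabla v$, where $v:B_1\to\mathbb R^n$ consists of $n$ of the components of $u$. Fix such a $v$. Let $S\subset B_s$ be a compact set on which $v$ agrees with a $C^1$ map. Their gradients then agree a.e. on $S$. By Lusin approximation [6, §6.6], $|B_s\setminus S|$ can be made arbitrarily small. The set $K=v(S)$ is compact, and the area formula gives
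$$|K|\le\int_S|\det\nabla v|.\tag{6}$$

Take $\rho$ and $\Phi$ as in Lemma 2. Let $\eta\ge0$ be Lipschitz, compactly supported in $B_1$, and equal to $1$ on $B_s$. Test the $n$ equations corresponding to $v$ with $\eta\,(\nabla\Phi)(v)$. This gives
$$\int\eta\,|\nabla u|^{n-2}\operatorname{tr}\big(\nabla v^\top D^2\Phi(v)\,\nabla v\big)\le\rho\int\big(\eta|g|+|\nabla\eta||\nabla u|^{n-1}\big).\tag{7}$$
The matrix under the trace is symmetric and nonnegative. On $S$ its determinant is at least $(\det\nabla v)^2$. By the arithmetic–geometric mean inequality, its trace there is at least $n|\det\nabla v|^{2/n}$. Also $|\nabla u|\ge|\det\nabla v|^{1/n}$. Hence the left side of (7) is at least $\int_S|\det\nabla v|$.

Let $\rho\downarrow(|K|/|B_1|)^{1/n}$ and use (6). We obtain
$$\Big(\int_S|\det\nabla v|\Big)^{1-1/n}\le C\int\big(\eta|g|+|\nabla\eta||\nabla u|^{n-1}\big).$$
Let $|B_s\setminus S|\to0$ and sum over the $n+1$ choices of $v$. Finally, take $\eta$ radial, decreasing linearly from $1$ to $0$ on $s\le|x|\le s+h$, and let $h\to0$. This gives (5) for a.e. $s$. ∎

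**Proof of Theorem A.** Let $B\subset\mathbb B$ have small radius. Put $\varepsilon=\varepsilon(B)$ and rescale $B$ to $B_1$. We have $\int_{B_s}|g|\le\Lambda\int_{B_s}|Ju|$, and $\int_{B_s}|Ju|\le\int_B|\nabla u|^n$ is as small as we wish. So the first term on the right of (5) is at most half of the left side. Absorb it and integrate over $s\in(\frac12,1)$. Since $p>n-1$,
$$\Big(\int_{B_{1/2}}|Ju|\Big)^{1-1/n}\le C\int_{B_1}|\nabla u|^{n-1}\le C\varepsilon^{n-1}.$$
Thus $\|g\|_{L^1(B_{1/2})}\le C\varepsilon^n$. Lemma 1 applies to $u$ on $B_{1/2}$ with $\delta=C\varepsilon^{n/(n-1)}$, and gives
$$a(u,\tfrac14B)\le\big(\theta+C\varepsilon^{1/(n-1)}\big)\varepsilon.$$
By (1), this proves (2) with $\tau=\frac14$ and $\lambda=\frac12(1+\theta)$. ∎

## 4. n-harmonic maps

We unroll $u$ into a map $v$ with values in $\mathbb R^m$, $m=\dim N$. Its gradient has almost the same length as that of $u$, and it almost solves $\Delta_nv=0$. We then apply Lemma 1 to $v$.

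Let $B\subset\mathbb B$ be a ball, rescaled to $B_1$, and put $\varepsilon=\varepsilon(B)$. We assume $\varepsilon>0$, since otherwise (2) is trivial. Write $MF$ for the Hardy–Littlewood maximal function of $|F|\mathbf 1_B$, and put $f=M(\nabla u)$.

Fix $\chi\in C_c^\infty(B)$ with $\chi\ge0$ and $\int\chi=1$. For $F\in L^1(B)$, define
$$F_t(x)=\int F\big((1-t)x+tz\big)\chi(z)\,dz,\qquad x\in B,\quad 0<t\le1.$$
This is a weighted average of $F$ over the ball $(1-t)x+tB$, which has radius $t$, contains $x$, and lies in $B$. It is smooth in $(x,t)$, is bounded by $C\,MF(x)$, and tends to $F(x)$ at Lebesgue points as $t\to0$. Note that $F_1$ is constant. By the definition of $\varepsilon$,
$$(|\nabla u|)_t(x)\le Ch(x,t),\qquad h(x,t):=\min\big(f(x),\varepsilon/t\big).\tag{8}$$
Splitting the integral at $s=\varepsilon/f(x)$ gives
$$\int_t^1h(x,s)^2\,ds\le2\varepsilon\,h(x,t).\tag{9}$$

**Lemma 4.** *Let $u\in W^{1,n}(B,N)$, with $\varepsilon$ sufficiently small in terms of $n$ and $N$. There are $e\in W^{1,n}(B,\mathbb R^{d\times m})$ and $v\in W^{1,n}(B,\mathbb R^m)$ such that, almost everywhere, the columns of $e$ form an orthonormal basis of $T_uN$ and*
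$$|e^\top\nabla e|\le C\varepsilon f,\qquad|\nabla v-e^\top\nabla u|\le C\varepsilon^2f.\tag{10}$$

*Proof.* By Poincaré's inequality, the mean of $|u-u_t(x)|$ over $(1-t)x+tB$ is at most $C\varepsilon$. Hence $\operatorname{dist}(u_t(x),N)\le C\varepsilon$. For small $\varepsilon$, the nearest point $U(x,t)\in N$ to $u_t(x)$ is therefore a smooth function of $(x,t)$. Let $P(x,t)$ be the orthogonal projection of $\mathbb R^d$ onto $T_{U(x,t)}N$. Differentiating the definition of $u_t$ and using (8), we see that all first derivatives of $U$ and $P$, in $x$ and in $t$, are bounded by $Ch$. Below, $\nabla$ and $\partial_i$ act on $x$.

*The frame.* The map $U(\cdot,1)$ is constant. Fix an orthonormal basis of the tangent space at its value, and parallel transport this basis along each curve $t\mapsto U(x,t)$. That is, solve the linear ODE $\partial_te=(\partial_tP)e$ starting from $t=1$. The solution $e(x,t)$ is smooth and satisfies
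$$e^\top e=\mathrm{Id},\qquad ee^\top=P,\qquad e^\top\partial_te=0.$$
Put $\omega_i=e^\top\partial_ie$. Differentiating $e=Pe$ gives
$$\partial_ie=(\partial_iP)e+e\,\omega_i.\tag{11}$$
Using $\partial_i(e^\top\partial_te)=0$, and then (11) and $e^\top\partial_te=0$, we find
$$\partial_t\omega_i=(\partial_te)^\top\partial_ie-(\partial_ie)^\top\partial_te=e^\top\big(\partial_tP\,\partial_iP-\partial_iP\,\partial_tP\big)e.$$
Thus $|\partial_t\omega_i|\le Ch^2$. Since $\omega_i=0$ at $t=1$, (9) gives
$$|\omega_i|\le C\varepsilon h.\tag{12}$$

*The unrolled map.* Define $V(x,t)\in\mathbb R^m$ by $\partial_tV=e^\top\partial_tU$ and $V(\cdot,1)=0$. The first derivatives of $U$ are tangent to $N$, so they are fixed by $ee^\top$. Hence
$$\partial_t\big(\partial_iV-e^\top\partial_iU\big)=(\partial_ie)^\top\partial_tU-(\partial_te)^\top\partial_iU=\omega_i^\top e^\top\partial_tU.$$
By (12), the right side is bounded by $C\varepsilon h^2$. Since $\partial_iV-e^\top\partial_iU=0$ at $t=1$, a second use of (9) gives
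$$|\nabla V-e^\top\nabla U|\le C\varepsilon^2h.\tag{13}$$

*The limit $t\to0$.* By (11)–(13), we have $|\nabla U|+|\nabla e|+|\nabla V|\le Cf$ for every $t$. By the maximal theorem, $f\in L^n$. Subtract from $V(\cdot,t)$ its mean. Along a sequence $t\to0$, the maps $U,e,V$ then converge weakly in $W^{1,n}(B)$ and almost everywhere. The first limit is $u$. Call the other two $e$ and $v$.

The frames are bounded and converge a.e., so the limit is an orthonormal frame of $T_uN$, and the products $e^\top\nabla e$ and $e^\top\nabla U$ pass to the limit weakly in $L^n$. A pointwise bound by a fixed multiple of $f$ defines a closed convex subset of $L^n$, so it survives weak limits. Since $h\le f$, (12) and (13) give (10). ∎

The higher derivatives enter only through the next lemma.

**Lemma 5.** *If $n$ is even and $u\in W^{n/2,2}(B)$, then*
$$\int_B|\nabla u|^n\le C\sigma\varepsilon^{n-2},\qquad\sigma:=\varepsilon^2+\int_B|\nabla^{n/2}u|^2.$$

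*Proof.* This is trivial for $n=2$, so let $\ell=n/2-1\ge1$. Fix a Lebesgue point $x$ of $\nabla u$ at which $G=M(\nabla^{n/2}u)(x)$ is finite. Put $\phi(t)=(\nabla u)_t(x)$ and $\phi(0)=\nabla u(x)$. Then $\phi$ is continuous on $[0,1]$. For $t>0$ we have $|\phi(t)|\le C\varepsilon/t$ by (8), and $|\phi^{(\ell)}(t)|\le CG$ by differentiation under the integral.

For $0<t\le1/\ell$, the finite difference $\sum_{j=0}^\ell(-1)^j\binom\ell j\phi(jt)$ is therefore bounded by $CGt^\ell$. Isolating the term $j=0$ gives
$$|\nabla u(x)|\le C\big(\varepsilon/t+Gt^\ell\big).$$
Choose $t=\ell^{-1}\big(\varepsilon/(\varepsilon+G)\big)^{2/n}$. Then $|\nabla u(x)|^n\le C\varepsilon^{n-2}(\varepsilon+G)^2$. Integrate over $B$ and apply the maximal theorem in $L^2$. ∎

**Proof of Theorem B.** Let the original radius of $B$ be small, and take $e$ and $v$ from Lemma 4. Put $\xi=e^\top\nabla u$ and $E=\int_B|\nabla u|^n$. The derivatives of $u$ are tangent to $N$, so $\nabla u=e\xi$ and $|\xi|=|\nabla u|\le f$.

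Let $\varphi$ be an $\mathbb R^m$-valued test map on $B$. Then $e\varphi$ is a test map tangent to $N$ at $u$, whereas $A_u(\nabla u,\nabla u)$ is normal. The equation gives
$$0=\int_B|\nabla u|^{n-2}\nabla u\cdot\nabla(e\varphi)=\int_B|\xi|^{n-2}\xi\cdot\big(\nabla\varphi+(e^\top\nabla e)\varphi\big).$$
By (10), we have $|e^\top\nabla e|\le C\varepsilon f$ and
$$\big||\nabla v|^{n-2}\nabla v-|\xi|^{n-2}\xi\big|\le C\varepsilon^2f^{n-1}.$$
Since $\int f^n\le CE$, it follows that
$$\Big|\int_B|\nabla v|^{n-2}\nabla v\cdot\nabla\varphi\Big|\le C\varepsilon E\,\|\varphi\|_{L^\infty}+C\varepsilon^2E^{1-1/n}\|\nabla\varphi\|_{L^n}.$$
By (1), $\varepsilon^2E^{1-1/n}\le C\varepsilon E$. By Lemma 5, $\varepsilon E\le C\sigma\varepsilon^{n-1}$. So $v$ satisfies (3) with $\delta=C\sigma^{1/(n-1)}\varepsilon$.

Finally, (10) and the maximal theorem in $L^p$ give
$$\big\||\nabla v|-|\nabla u|\big\|_{L^p(B)}\le C\varepsilon^2\|\nabla u\|_{L^p(B)}\le C\varepsilon^3.$$
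Lemma 1, applied to $v$, therefore yields
$$a(u,\tfrac12B)\le\big(\theta+C\varepsilon^2+C\sigma^{1/(n-1)}\big)\varepsilon.$$
By absolute continuity of the integral, $\varepsilon$ and $\sigma$ tend to zero uniformly with the original radius of $B$. This proves (2) with $\tau=\frac12$ and $\lambda=\frac12(1+\theta)$. ∎
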